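# Anderson transition and mobility edges on hyperbolic lattices in the limit of large polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical work by Li, Peng, Wang and Hu suggests that the Anderson transition on the hyperbolic $\{p,q\}$ lattice approaches that of the Bethe lattice as $p\to\infty$. We prove that the phase diagram converges, for every fixed $q\ge3$ and at arbitrary disorder strength. Near every delocalized point inside the Bethe spectrum, the hyperbolic lattice has purely absolutely continuous spectrum once $p$ is large. Near every point where a real cavity solution is linearly stable, it is localized. Mobility edges therefore exist, and they accumulate only where the cavity condition $(q-1)\lambda_{1/2}=1$ holds. The results cover both infinite tilings and randomly connected boundaries. For sufficiently large fixed $q$, the critical disorder at the band center converges to its Bethe value.

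**Introduction.** Disorder can drive a quantum particle from extended to localized states [1]. On the Bethe lattice this Anderson transition is described by a closed cavity equation [2]. Hyperbolic lattices also grow exponentially, but their loops destroy that equation. Simulations nevertheless find a transition at strong disorder [3,4]. Li, Peng, Wang and Hu [4] studied $\{3,8\}$ and $\{4,8\}$ samples with randomly connected boundaries and observed mobility edges. They argued that the transition point saturates, as $p\to\infty$, at the value given by the cavity criterion of Ref. [5].

Rigorous results do not reach this prediction. Localization is known at very strong disorder [6]. On trees, extended states are known at weak disorder and beyond [7–9], and the transition has been located at large degree [10–12]. For a hyperbolic tiling, Becker and Oltman [13] proved absolutely continuous (ac) spectrum on a set of energies of positive measure in the $\{4,5\}$ case, in a bounded range of disorder. A recent preprint treats weak disorder on $\mathbb Z^d$, $d\ge3$ [14]. Neither locates a transition.

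In this work we prove that both phases of the Bethe lattice persist on hyperbolic lattices with large polygons, arbitrarily close to the critical set. Neither weak disorder nor large degree is required.

## Results

**Hyperbolic lattices.** Fix $q\ge3$, put $K=q-1$, and let $(p-2)(q-2)>4$. Call a connected $q$-regular graph *$p$-sparse* if it has no cycle shorter than $p$ and every finite set $S$ of sites spans
$$e(S)\le \frac{p}{p-2}\,|S| \tag{1}$$
bonds. A *$p$-lattice* is a random $p$-sparse graph with a root $o$ that is unimodular [15]. This means that it obeys the mass-transport identity $\mathbb E\sum_yF(o,y)=\mathbb E\sum_xF(x,o)$ for all isomorphism-invariant $F\ge0$. We need three examples.

- The infinite $\{p,q\}$ tiling, for which (1) follows from Euler's formula.
- The Bethe lattice $\mathbb B$ of degree $q$, which is a $p$-lattice for every $p$.
- The limits of the samples of Ref. [4]. Complete an $N$-site patch of the tiling to a simple $q$-regular graph by pairing its missing bonds uniformly at random. Every local limit as $N\to\infty$ is a $p$-lattice (Supplementary Note 1).

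The Hamiltonian is $H=A+V$, where $A$ is the adjacency operator and the $V_x$ are independent and uniform on $[-W/2,W/2]$. We write $G(z)=(H-z)^{-1}$ and work inside the Bethe spectrum,
$$\Omega=\{(E,W):\ W>0,\ |E|<2\sqrt K+W/2\}.$$

**Emergence of mobility edges.** A *real solution* at $(E,W)$ is a probability law $P$ on $\mathbb R$ that is reproduced by
$$\Gamma=\frac1{V-E-\sum_{k=1}^K\Gamma^{(k)}}, \tag{2}$$
where the variables on the right are independent and $\Gamma^{(k)}\sim P$. By Kolmogorov extension, $P$ defines variables $(V_x,\Gamma_x)$ that satisfy (2) at every site of the rooted $K$-ary tree. For the path $x_1,\dots,x_n$ from the root, put $\varphi(x_n)=(-1)^{n-1}\Gamma_{x_1}\cdots\Gamma_{x_n}$. Then $(H-E)\varphi=\delta_{x_1}$. We call $P$ *normalizable* if $\varphi\in\ell^2$ almost surely (a.s.).

Let $\lambda(P)$ be the exponential growth rate of $\mathbb E|\varphi(x_n)|^s$ in the limit $s\uparrow1$. This is the quantity $\lambda_{1/2}$ of Refs. [4,5]. We divide $\Omega$ into three sets:

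- $\mathcal D$, where no normalizable solution exists;
- $\mathcal L$, where some real solution has $K\lambda<1$;
- $\mathcal C$, the remainder.

A solution with $K\lambda<1$ is normalizable, so these sets are disjoint. The existence of a normalizable solution is the Simon–Wolff condition for point spectrum [16] (see Methods). Thus $\mathcal D$ is the entire delocalized phase of $\mathbb B$ in $\Omega$.

**Theorem 1.** *Each point of $\mathcal D\cup\mathcal L$ has a closed rectangular neighborhood $I\times I'$ and a threshold $p_0$ such that (a) or (b) holds on every $p$-lattice with $p\ge p_0$, for every $W\in I'$.*

*(a) If the point is in $\mathcal D$, then a.s. the spectrum of $H$ fills $I$ and is purely ac there.*

*(b) If the point is in $\mathcal L$, there are $s\in(\frac12,1)$, $\mu>0$ and $C$, independent of the graph, such that*
$$\sum_y e^{\mu d(x,y)}\,\mathbb E_V|G(x,y;E+i\eta)|^s\le C \tag{3}$$
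*for all $x$, $E\in I$ and small $\eta>0$. The spectrum in $I$ is a.s. pure point.*

*(c) Every normalizable solution in $\Omega$ has $K\lambda\le1$. Hence at every point of $\mathcal C$ there is a real solution with $K\lambda=1$.*

For a given lattice, call $(E,W)$ *extended* or *localized* if the conclusion of (a) or (b), respectively, holds in a neighborhood. Otherwise call it a *transition point*. The extended and localized sets are open and disjoint. Any path from $\mathcal D$ to $\mathcal L$ therefore contains a transition point for all large $p$. As $p\to\infty$, every limit in $\Omega$ of transition points lies in $\mathcal C$.

**Inverse participation ratio of finite samples.** The two phases can also be seen in the finite samples. Let $(E_k,\psi_k)$ be the normalized eigenpairs, and put $\mathrm{IPR}_k=\sum_x|\psi_k(x)|^4$.

**Theorem 2.** *Take $I$, $W$ and $p$ as in Theorem 1, and consider $N$-site samples with randomly connected boundaries as $N\to\infty$. In case (a),*
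$$\frac1N\,\mathbb E\sum_{E_k\in I}\mathrm{IPR}_k\to0 .$$
*In case (b), with probability tending to one over the connections,*
$$\frac1N\,\mathbb E_V\sum_{E_k\in I}\mathrm{IPR}_k^{-1}\le C .$$

The proof is in Supplementary Note 1.

**Anderson transition in the limit of large polygons.** Define the critical disorder $W_c$ of a lattice as the largest $W$ for which $(0,W)$ is not localized.

**Theorem 3.** *Fix $q\ge3$. Along any sequence of $p$-lattices with $p\to\infty$, the values $W_c$ eventually stay in a compact subset of $(0,\infty)$. Each limit point $W$ has $(0,W)\in\mathcal C$, and so solves $(q-1)\lambda_{1/2}=1$. There is $q_0$ such that, for each fixed $q\ge q_0$,*
$$\lim_{p\to\infty}W_c=W_c(\mathbb B).$$

*Proof.* All $q$-regular graphs are localized above a common value of $W$ [6]. On the rooted tree, the Green function of the root at $z=i\eta$ tends in probability to $i/\sqrt K$ as $(W,\eta)\to0$ [7,17]. A normalizable solution would make its limit as $\eta\to0$ real. So $(0,W)\in\mathcal D$ for small $W$, and Theorem 1(a) bounds $W_c$ from below.

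The point $(0,W_c)$ is a limit of localized points, so it is a transition point. Theorem 1 then places its limits in $\mathcal C$.

For large $q$, Supplementary Note 2 shows that $(0,K\ln K)\in\mathcal D$ and that at most one $W\ge K\ln K$ has $(0,W)\in\mathcal C$. All limit points therefore coincide. The constant sequence $\mathbb B$ identifies the limit. ∎

## Discussion

We have shown that the cavity equation determines the $p\to\infty$ phase diagram away from its own critical set. Random boundary connections change a finite fraction of all bonds, yet they lead to the same limit as the infinite tiling.

Some questions remain open. The threshold $p_0$ comes from a compactness argument and is not explicit, so we make no claim about $\{3,8\}$ or $\{4,8\}$. We do not prove that $W_c$ increases with $p$, and we do not treat critical exponents. For $q<q_0$, we obtain convergence of $W_c$ to a single number only if the cavity condition has a single root. That is a question about the tree alone. For $q=8$ it is supported by the numerics of Ref. [4] but is not proved here.

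The closest rigorous work is Ref. [13], which extends the resonance method of Aizenman and Warzel [8] to a lattice with small loops. It gives a sufficient condition for ac spectrum, whereas Theorem 1 approaches the transition from both sides. Part (c) is a bounded-disorder counterpart of the free-energy criterion of Ref. [8].

Theorem 1 is an analogue of the locality of the percolation threshold proved by Benjamini, Nachmias and Peres [18], and the proof of (a) borrows from percolation theory. The exclusion of ends by invariance follows Ref. [19]. The junction count is a variant of those in Refs. [20,21]. Part (b) starts from the self-avoiding-walk form of the fractional moment method [6,22].

## Methods

We first collect resolvent bounds, and then prove parts (c), (a) and (b) of Theorem 1 in that order. The constants $c,C>0$ may change from line to line.

**Resolvent bounds.** Let $\operatorname{Im}z>0$. Write $G_S$ for the block of $G$ on $S$, and $G^{(S)}$ for the resolvent with $S$ deleted. For disjoint finite sets, the Schur complement gives
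$$\det G_{S\cup S'}=\det G_S\,\det G^{(S)}_{S'} . \tag{4}$$
Also $G(x,x)=(V_x-\sigma_x)^{-1}$, where $\sigma_x$ does not depend on $V_x$. Fix $s<1$. Averaging one site at a time gives $\mathbb E_{V_S}|\det G_S|^s\le c_s^{|S|}$, with $c_s=(2/W)^s/(1-s)$.

For general minors with $|S|=|S'|$ we have
$$\mathbb E_{V_{S\cup S'}}|\det G_{S,S'}|^s\le C_s^{|S|},\qquad C_s=(1+c_s)^2 . \tag{5}$$
Indeed, $X=G_{S\cup S'}$ has $\operatorname{Im}X\ge0$, so $|\det(1-iX)|^2\ge\det(1+X^*X)$. The right side is the sum of the squared moduli of all minors of $X$. Expanding $\det(1-iX)$ in principal minors proves (5).

**Cavity method.** Suppose that a.s. $(H-E)\varphi=\delta_{x_1}$ has an $\ell^2$ solution on the rooted tree. Then $(H-E-i\eta)^{-1}\delta_{x_1}$ converges in norm to a real vector as $\eta\downarrow0$, and the same holds in every subtree. The cavity recursion and the product formula pass to the limit and give a normalizable solution. The converse is immediate. This is the equivalence with the Simon–Wolff condition.

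Now fix a real solution at $(E,W)\in\Omega$. Along a ray, $\Gamma_j=1/(U_j-\Gamma_{j+1})$, where the $U_j$ are independent copies of $U=V-E-\sum_{k=1}^{K-1}\Gamma^{(k)}$. Since $1/\Gamma$ has density at most $1/W$, the density of $\Gamma$ is at most $1/(W\gamma^2)$. Hence $U$ and $U-\Gamma$ have continuous densities bounded by $C/(1+u^2)$.

The density of $U$ is also strictly positive. To see this, choose $|v|<W/2$ with $|v-E|<2\sqrt K$ such that the elliptic map $\gamma\mapsto1/(v-E-K\gamma)$ has irrational rotation number. The support of $P$ is uncountable, so it contains a point whose orbit avoids $\infty$. By (2), it contains this dense orbit. Thus $P$ has full support, and positivity follows.

Put
$$T(U)=\begin{pmatrix}U&-1\\1&0\end{pmatrix},\qquad T_n=T(U_1)\cdots T(U_n).$$
Then
$$T_n(1,\Gamma_{n+1})^{\mathsf T}=(\Gamma_1\cdots\Gamma_n)^{-1}(1,\Gamma_1)^{\mathsf T}. \tag{6}$$
The sequence $\mathbb E\|T_n\|^{-1}$ is supermultiplicative, so its $n$-th root converges to its supremum, which we call $\lambda$. Let $J_n$ be the Jacobi matrix with diagonal $U_1,\dots,U_n$ and unit hopping. For $s<1$,
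$$c\,\mathbb E\|T_n\|^{-1}\le\mathbb E|\Gamma_1\cdots\Gamma_n|^s\le C\lambda^{sn},\qquad \mathbb E|\det J_n|^{-s}\le C\lambda^{sn}. \tag{7}$$

The lower bound follows from (6) and $\|T_n\|\ge1$. For the upper bounds, write
$$\det J_n=(U_1,-1)\,T(U_2)\cdots T(U_{n-1})\,(U_n,1)^{\mathsf T}.$$
Replacing $U_n$ by $U_n-\Gamma_{n+1}$ in this expression gives $(\Gamma_1\cdots\Gamma_n)^{-1}$. The density bound implies $\mathbb E|aU+b|^{-s}\le C(a^2+b^2)^{-s/2}$, and likewise for $U-\Gamma$. Apply this at both ends and then use Jensen's inequality. This proves (7), which also identifies $\lambda$ with $\lambda(P)$.

*Proof of Theorem 1(c).* Let $a_n=\inf_{\|v\|=1}\mathbb P(\|T_nv\|\le\frac12)$. We first show that
$$a_{n+4}\ge c\,\mathbb E\|T_n\|^{-1}. \tag{8}$$
The matrix $T(U)$ acts on slopes by $\gamma\mapsto1/(U-\gamma)$. Restrict to $|U|\le3$, so that $\|T(U)\|\le4$. Positivity of the density gives three facts.

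1. Any slope is sent into $[-1,1]$ with probability at least $c$.
2. From a slope in $[-1,1]$, the next slope has angular density at least $c$ on $|\gamma|\ge\frac12$.
3. One further step gives angular density at least $c$ on $|\gamma|\le1$.

So after three such steps, any unit vector has norm at most $64$ and a direction with density at least $c$ everywhere.

Next, conditionally on $T_n$, we have $256\le\|T_{n+1}\|\le C\|T_n\|$ with probability at least $c$. For this take $|U_{n+1}|\le3$ if $\|T_n\|\ge2^{10}$, and $U_{n+1}\in[2^{18},2^{18}+1]$ otherwise. A matrix in $SL_2(\mathbb R)$ of norm $\tau\ge256$ contracts an arc of directions of length $c/\tau$ by a factor of at least $128$. This proves (8).

Let $P$ be normalizable, and define
$$Y_x=(1+\Gamma_x^2)^{-1/2}\sup_y|\Gamma_x\cdots\Gamma_y|,$$
where $y$ runs over $x$ and its descendants. Then $0<Y_x<\infty$. By (6), $Y_{x_1}\ge Y_{x_{n+1}}/\|T_nv\|$, where $v$ is the unit vector along $(1,\Gamma_{n+1})$. The matrix $T_n$ is independent of the subtree at $x_{n+1}$.

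The tail $h(t)=\mathbb P(Y>t)$ therefore satisfies $h(2t)\ge a_nh(t)$, so it never vanishes. Apply the Bonferroni inequality to the $K^n$ independent subtrees $n$ levels below the root:
$$h(t)\ge K^na_nh(t)-K^{2n}h(t)^2 .$$
Dividing by $h(t)$ and letting $t\to\infty$ gives $K^na_n\le1$. With (8), this gives $K\lambda\le1$. ∎

**Level sets of wave functions.** Part (a) rests on the following statement.

**Proposition.** *Let $(E,W)\in\Omega$. Take $p_n$-lattices with $p_n\to\infty$, disorder $W_n\to W$, and $z_n=E_n+i\eta_n\to E$ with $\eta_n>0$. If $\operatorname{Im}G_n(o,o;z_n)\to0$ in probability, then a normalizable solution exists at $(E,W)$.*

We construct a limiting wave function on the tree. We then show in turn that it decays in all but at most two directions, that it decays in every direction, and that it is square summable.

*Step 1: a real Green function on the tree.* Pull back $V$ and $G_n$ by a uniformly random root-preserving covering map from $\mathbb B$. The resulting law is invariant under automorphisms that fix $o$. By mass transport it is also invariant under reversal of a bond, and hence under all of $\operatorname{Aut}\mathbb B$. Each fixed ball is mapped isomorphically for large $n$.

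For a ball $\Lambda$ about $o$, the Schur complement gives
$$G(\cdot,\Lambda)\,(V_\Lambda-M)=\Phi , \tag{9}$$
where $\Phi$ restricts to the identity on $\Lambda$. The pair $(M,\Phi)$ is built from $G^{(\Lambda)}$, so it is independent of $V_\Lambda$. The symmetric matrix $M$ agrees with $z-A$ unless both indices lie on the outer sphere of $\Lambda$.

All these entries are tight by (5). Pass to a subsequence along which they converge jointly in law, for all $\Lambda$. The limit satisfies $(H-E)G=1$. It retains (9), the independence and the invariance. Since $\operatorname{Im}G_n$ is positive semidefinite and its diagonal tends to zero, $G$, $M$ and $\Phi$ are real.

Taking $\Lambda=\{o\}$ shows that $G(o,o)\ne0$. Put
$$\sigma_x=V_x-1/G(x,x),\qquad \psi=G(\cdot,o)/G(o,o).$$

*Step 2: varying the potential in a ball.* For a large ball $\Lambda$, the following hold conditionally on $(M,\Phi)$.

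(i) For any given proper subspace of $\mathbb R^\Lambda$, a.s. no column of $G_\Lambda=(V_\Lambda-M)^{-1}$ lies in it.

(ii) With positive probability, some $x\in\Lambda$ has $|\sigma_x|<W/2$.

For (i), suppose that the rational function $\langle w,G_\Lambda\delta_x\rangle$ of $V_\Lambda$ vanishes identically. Differentiating in $V_y$ for a neighbor $y$ gives $\langle w,G_\Lambda\delta_y\rangle G(y,x)\equiv0$. But $G(y,x)\not\equiv0$, because it equals $-t^{-2}+O(t^{-3})$ at $V_\Lambda=t\mathbf 1$. So the vanishing spreads to all columns, and $w=0$. A nonzero rational function vanishes only on a null set, which proves (i).

In particular $\psi(x)\ne0$ a.s. Since $\partial\sigma_o/\partial V_x=-\psi(x)^2$ for $x\ne o$, the law of $\sigma_o$ has no atoms.

For (ii), choose $v$ and $\epsilon>0$ with $|v|+\epsilon<W/2$ and $|E-v|<2\sqrt K$. There is a finitely supported unit vector $f$ with $\|(A+v-E)f\|<\epsilon$. Once its support is interior to $\Lambda$, the matrix $M$ has an eigenvalue within $\epsilon$ of $v$. The number of negative eigenvalues of $V_\Lambda-M$ then differs between two generic points of the open cube $(-W/2,W/2)^\Lambda$. Join them by changing one coordinate at a time. At some step the determinant crosses zero, and this happens at $V_x=\sigma_x$. Thus $|\sigma_x|<W/2$ on an open subset of the cube.

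*Step 3: approximation by square-summable functions.* Let $\rho=W^{-1}1_{(-W/2,W/2)}$. Define finite measures on functions on $\mathbb B$ by
$$Q_n(F)=\frac{\eta_n}{\pi}\,\mathbb E\sum_y|G_n(o,y)|^2\,F\!\left(\frac{G_n(\cdot,y)}{G_n(o,y)}\right),\qquad Q(F)=\mathbb E[\rho(\sigma_o)F(\psi)].$$
Here $y$ runs over the $n$-th lattice, and the function is pulled back to $\mathbb B$. We claim that $Q_n\to Q$ weakly in the product topology.

With $\psi_n=G_n(\cdot,o)/G_n(o,o)$, we have $G_n(x,y)=\psi_n(x)G_n(o,y)+G_n^{(o)}(x,y)$. For $x\ne o$, the Ward identity $\eta\sum_y|G(x,y)|^2=\operatorname{Im}G(x,x)$ gives
$$\eta_n\sum_y|G_n(o,y)|^2\min\Big\{1,\Big|\frac{G_n(x,y)}{G_n(o,y)}-\psi_n(x)\Big|^2\Big\}\le\min\{\operatorname{Im}G_n(o,o),\operatorname{Im}G_n^{(o)}(x,x)\}.$$
The average of the right side over $V_o$ is at most $\min\{\pi/W_n,\operatorname{Im}G_n^{(o)}(x,x)\}$. Its expectation tends to zero, because the limit of $G_n^{(o)}(x,x)$ is real.

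For bounded Lipschitz $F$ that depends on finitely many sites, we conclude that
$$Q_n(F)=\pi^{-1}\mathbb E[\operatorname{Im}G_n(o,o)\,F(\psi_n)]+o(1).$$
Now $\psi_n$ does not depend on $V_o$. The average of $\pi^{-1}\operatorname{Im}G_n(o,o)$ over $V_o$ is the Poisson integral of the uniform density at $\sigma_{o,n}$. It is bounded, and it converges jointly in law with $\psi_n$ to $\rho(\sigma_o)$, because $\sigma_o\ne\pm W/2$ a.s. This proves the claim.

*Step 4: at most two ends.* Let $S$ be a finite set in a $p$-sparse graph with $p>2R+2$. Call $v$ a *$(k,R)$-junction* of $S$ if three branches of the ball of radius $R$ about $v$ each contain at least $k$ points of $S$. Then
$$\#\{\text{junctions}\}\le(1/k+C_R/p)\,|S| . \tag{10}$$

To prove this, let $\mathcal N$ be the subgraph induced on the $R$-neighborhood of $S$. Every component that contains a cycle has at least $p$ sites. By (1), deleting at most $3|\mathcal N|/(p-2)$ bonds leaves a forest. At most $C_R|S|/p$ sites are within distance $R$ of a deleted bond.

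Root each tree of the forest, and call a site *heavy* if its descendants, including itself, contain $k$ points of $S$. The heavy sites form a rooted subforest with at most $|S|/k$ leaves. Every junction farther than $R$ from the deleted bonds has two heavy children. There are fewer such sites than leaves, which proves (10).

For $f\in\ell^2$, apply (10) to $S_t=\{|f|>t\}$ and use $\int_0^\infty|S_t|\,2t\,dt=\|f\|^2$. With $b_r$ the volume of a ball of radius $r$ in $\mathbb B$,
$$\sum_x\int_0^{|f(x)|}1\{x\text{ is within }r\text{ of a junction of }S_t\}\,2t\,dt\le b_r\Big(\frac1k+\frac{C_R}p\Big)\|f\|^2 .$$
Take $f=G_n(\cdot,o)$, average, and use mass transport. For large $n$ this gives $Q_n(F)\le b_r(1/k+C_R/p_n)\,Q_n(1)$, where
$$F(f)=\int_0^11\{o\text{ is within }r\text{ of a junction of }\{|f|>t\}\}\,2t\,dt .$$
This $F$ is lower semicontinuous, so $Q(F)\le b_rQ(1)/k$. Let $R\to\infty$, then $k\to\infty$, then $r\to\infty$. We find that $Q$-a.e., for almost every $t\in(0,1)$, no site has three branches that each contain infinitely many points of $\{|\psi|>t\}$.

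Call a boundary point $\xi$ of $\mathbb B$ an *end of $f$* if $\limsup_{x\to\xi}|f(x)|>0$. We have shown that $\psi$ has at most two ends, $Q$-a.e.

*Step 5: no ends.* By invariance, a.s. every column $G(\cdot,x)$ with $|\sigma_x|<W/2$ has at most two ends. For fixed $\xi$, the vectors $u$ for which $\xi$ is not an end of $\Phi u$ form a subspace.

Suppose that the functions in the range of $\Phi$ had three distinct ends between them. By (i), a.s. every column $G(\cdot,x)=\Phi G_\Lambda\delta_x$ with $x\in\Lambda$ would have all three. This contradicts (ii). Letting $\Lambda$ grow, we see that all columns of $G$ together have at most two ends.

If this set of ends were nonempty with positive probability, a uniformly chosen element would define an $\operatorname{Aut}\mathbb B$-invariant probability measure on the boundary. A half-tree would then have measure both $1/q$ and $1/2$, which is impossible. Hence $\psi(x)\to0$ at infinity.

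*Step 6: square summability.* Let the automorphism $g$ exchange $o$ and $x$. Then, for $F\ge0$,
$$Q\big[F(\psi)\,|\psi(x)|^2\big]=Q\big[F(\psi\circ g/\psi(x))\big]. \tag{11}$$
Indeed, suppose first that $F$ is bounded and continuous, and vanishes unless $|\psi(x)|$ lies in a compact subset of $(0,\infty)$. The identity holds for $Q_n$ by mass transport, and it passes to the limit. It extends to all $F\ge0$ because $\psi(x)\ne0$.

By Step 5, $|\psi|$ attains its maximum on a finite set. Let $(m_x)$ be the uniform probability distribution on that set, and let $\chi=1\{\psi\notin\ell^2\}$. Taking $F=m_o\chi$ in (11) and summing over $x$ gives
$$Q\big[m_o\chi\,\|\psi\|^2\big]=Q[\chi].$$
The left side is $0$ or $\infty$, and the right side is finite. So $\psi\in\ell^2$, $Q$-a.e.

Apply (i) and (ii) as in Step 5, now to the subspace $\{u:\Phi u\in\ell^2\}$. This shows that $\psi\in\ell^2$ a.s. On the branch rooted at a neighbor $x$ of $o$, the function $-\psi$ solves $(H-E)\varphi=\delta_x$. A normalizable solution therefore exists. ∎

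*Proof of Theorem 1(a).* By the Proposition, a point of $\mathcal D$ has a neighborhood $I\times I'$ and constants $p_0$ and $c>0$ such that
$$\mathbb E\min\{1,\operatorname{Im}G(o,o;E+i\eta)\}\ge c \tag{12}$$
throughout the neighborhood, for $0<\eta<c$ and all $p$-lattices with $p\ge p_0$.

We use a theorem of Jakšić and Last [23, Corollaries 1.1.1 and 1.1.3]. On a connected graph with independent absolutely continuous potentials, the set $\{E:\operatorname{Im}G(x,x;E+i0)>0\}$ a.s. equals, up to null sets, a set $\Sigma$ that depends on neither $x$ nor $V$. Moreover, a.s. there is no singular spectrum on any fixed representative of $\Sigma$.

On an ergodic $p$-lattice $\Sigma$ is nonrandom. By (12) and bounded convergence, it contains almost every point of $I$. This proves (a) in the ergodic case. Every $p$-lattice is a mixture of ergodic ones [15]. ∎

**Self-avoiding walks.** We now prove Theorem 1(b). Iterate $G(x,y)=-G(x,x)\sum_{x'\sim x}G^{(x)}(x',y)$, valid for $y\ne x$, and use (4):
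$$|G(x,y)|\le\sum_{\omega:x\to y,\ |\omega|\le n}|\det G_\omega|+\frac q\eta\sum_{|\omega|=n}|\det G_\omega| . \tag{13}$$
Both sums run over self-avoiding paths from $x$, and $|\omega|$ counts sites.

Fix a real solution $P$ at $(E_0,W_0)$ with $K\lambda<1$. Choose $s\in(\frac12,1)$ and $\lambda^s<\theta_0<\theta<1/K$. It suffices to show that every path satisfies
$$\mathbb E|\det G_\omega|^s\le C\theta^{|\omega|} \tag{14}$$
for $(z,W)$ near $(E_0,W_0)$ and $p$ large. Then (3) follows from (13) as $n\to\infty$, and pure point spectrum follows from Ref. [16].

Put $a=\mathbb E|\det J_m|^{-s}$. By (7), we can fix $m$ so that $3aC_s\le\theta_0^{m+1}$ for $W$ near $W_0$. A depth $R$ will be chosen below.

*Step 1: most of a path has tree-like surroundings.* Let $|\omega|=n$, and let $\mathcal N$ be the subgraph induced on the $(R+1)$-neighborhood of $\omega$. Take a spanning tree of $\mathcal N$ that contains $\omega$ and joins every other site to $\omega$ by a shortest path. By (1), it omits at most $1+C_Rn/p$ bonds.

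Call an interior site $j$ of $\omega$ *clean* if no omitted bond touches $j$ or a site hanging from $j$. A clean site carries $K-1$ complete $K$-ary side branches down to depth $R+1$. The branches of different sites are disjoint.

Cut $\omega$ into consecutive groups of $m+1$ sites. In each group that consists of clean sites, call the first $m$ sites a *block*. If there are $k$ blocks, then
$$n-k(m+1)\le C_{m,R}\,(1+n/p). \tag{15}$$
By (4), we may average over the path sites outside the blocks and delete them, at a cost $C_s$ per site.

*Step 2: trial functions.* In the side branches of each block site $j$, place independent auxiliary variables $\gamma_u\sim P$ at depth $R$. At smaller depths, put $\gamma_u=(V_u-z-\sum_{u'}\gamma_{u'})^{-1}$, where $u'$ runs over the children of $u$. Set $f_j(j)=1$ and $f_j(u)=-\gamma_uf_j(u^-)$ down to depth $R$, where $u^-$ is the parent of $u$. Set $f_j=0$ elsewhere.

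Let $B$ be any union of blocks. Let $H'$ and $G'$ refer to the graph with $\omega\setminus B$ deleted. For $j\in B$,
$$(H'-z)f_j=\sum_{l\in B}J_{lj}\delta_l+e_j . \tag{16}$$
Here $J=\bigoplus_iJ^i$ consists of one Jacobi matrix per block, with diagonal entries $V_j-z-\sum_{u^-=j}\gamma_u$. The error $e_j$ is supported at depths $R$ and $R+1$, where
$$|e_j(u)|\le\bar e_j(u):=|f_j(u^-)|+C|f_j(u)| .$$
This bound does not involve the potentials on $\omega$ or at depths $R$ and $R+1$.

Applying $G'$ to (16) gives $G'_BJ=1-[(G'e_j)(l)]_{l,j\in B}$. Expanding the determinant in principal minors, and then in columns, yields
$$|\det G'_B|\le\prod_i|\det J^i|^{-1}\sum_{S\subset B}\ \sum_{(u_j)_{j\in S}}\ \prod_{j\in S}\bar e_j(u_j)\,\big|\det G'_{S,\{u_j\}}\big| . \tag{17}$$

*Step 3: averaging.* Call block $i$ *good* if $|\det J^i|>\kappa$ and $\sum_u\bar e_j(u)^s<\epsilon$ for each of its sites $j$. Otherwise call it *bad*. These events involve disjoint sets of variables for different blocks. We sum over the set of bad blocks.

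Remove the bad blocks one at a time by (4), averaging only over the potentials in the block itself. Fix $s'\in(s,1)$. By Hölder's inequality, each bad block leaves a factor that depends only on its own side variables and has mean at most
$$\beta=C_{s'}^m\,\mathbb P(\text{bad})^{1-s/s'} .$$

Apply (17) to the union of the good blocks. If a block meets $S$, bound $|\det J^i|^{-s}$ by $\kappa^{-s}$ and keep only the condition on $\bar e_j$. Otherwise bound it by $\max(\kappa,|\det J^i|)^{-s}$. Now only the minor depends on the potentials on $S\cup\{u_j\}$, so (5) applies to it. The remaining factors are independent between blocks. The total is at most
$$\Big(\mathbb E\max(\kappa,|\det J^1|)^{-s}+\kappa^{-s}\big[(1+C_s\epsilon)^m-1\big]+\beta\Big)^k . \tag{18}$$

*Step 4: choice of constants.* At $(z,W)=(E_0,W_0)$, the matrix $J^1$ has the law of $J_m$. At the same point, (7) gives $\mathbb E\sum_u\bar e_j(u)^s\le C(K\lambda^s)^R$. Write $V$ as $W$ times a fixed uniform variable. For fixed $R$, both $J^1$ and $\bar e_j$ then converge a.s. as $(z,W)\to(E_0,W_0)$.

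First choose $\kappa$ so that $\mathbb P(|\det J_m|\le\kappa)$ is small. Then choose $\epsilon$ so that the middle term of (18) is at most $a/2$. Finally choose $R$ large, and then the neighborhood small, so that $\beta\le a/2$ and the first term is at most $2a$. We obtain
$$\mathbb E|\det G_\omega|^s\le C_s^{\,n-km}(3a)^k\le\theta_0^{\,n}\,(C_s/\theta_0)^{\,n-k(m+1)} .$$
By (15), this gives (14) for large $p$. ∎

# Supplemental Material

The notes below treat (I) finite samples and (II) uniqueness of the critical disorder at large degree.

## Supplementary Note 1: RANDOMLY CONNECTED BOUNDARIES

**Geometry.** Call the bonds of the patch *old* and the added bonds *new*. By (1) and $(p-2)(q-2)>4$, the patch has at least $cN$ free bond ends. We assume that their number is even. A uniform pairing gives a simple graph with probability bounded below [24]. So any $j\le\sqrt N$ prescribed new bonds are all present with probability at most $(C/N)^j$.

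For a connected set $S$, take a spanning tree with as many old bonds as possible. The *surplus* of $S$ is the number of new bonds in $S$ that are not in this tree. An old component with $v$ sites has at most $p(v-1)/(p-2)$ bonds. Hence $e(S)\le p|S|/(p-2)+\text{surplus}$.

For $t=O(\ln N)$, the probability that a given site lies in a connected set of size $t$ with surplus at least $k$ is at most
$$C^t\,(Ct^2/N)^k . \tag{S1}$$
Indeed, there are at most $4^t$ tree shapes. Each old tree bond has at most $q$ choices. Each new tree bond has at most $N$ choices and costs $C/N$. Each surplus bond has at most $t^2$ choices and costs $C/N$.

For $k=1$ and bounded $t$, (S1) shows that a typical ball has no surplus, so all its cycles are old. Local limits are therefore $p$-sparse. They are unimodular because they are limits of finite graphs [15]. For any constant $L$, a union bound also gives a $k(L)$ such that, with probability tending to one, all connected sets of size at most $L\ln N$ have surplus at most $k(L)$.

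**Proof of Theorem 2.** Let $\mu_x$ be the spectral measure at $x$. In case (a), use
$$\sum_{E_k\in I}|\psi_k(x)|^4\le(\mu_x\otimes\mu_x)\{(E,E):E\in I\}.$$
The right side is bounded and upper semicontinuous in $\mu_x$. Along a locally convergent subsequence, the spectral measure at a uniform site converges in law. Its limit has no atoms in $I$ by Theorem 1(a). This proves the first claim.

In case (b), the proof of (14) used (1) only for the neighborhood of the path. A bounded surplus changes only the prefactor. So (14) holds for paths of length up to any fixed multiple of $\ln N$. Take $\eta=N^{-2/(1-s)}$, and take $n$ to be a large multiple of $\ln N$ in (13). This gives $\sum_y\mathbb E_V|G(x,y;E+i\eta)|^s\le C$.

Setting $\eta=0$ changes each entry by at most $\max_k\min\{\eta|E-E_k|^{-2},|E-E_k|^{-1}\}$. Since $s>\frac12$, the $s$-th power of this quantity has integral at most $CN\eta^{1-s}=C/N$. Therefore
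$$\sum_y\int_I\mathbb E_V|G(x,y;E)|^s\,dE\le C .$$

The spectrum is a.s. simple. At an eigenvalue with $\psi_k(x)\ne0$, the ratio $\psi_k(y)/\psi_k(x)$ is the value of $G(y,x)/G(x,x)$, which does not depend on $V_x$. Spectral averaging gives $\mathbb E_{V_x}\mu_x(dE)=\rho(\sigma_x(E))\,dE$. Also $|G(x,x)|\ge1/W$ whenever $\rho(\sigma_x)>0$. Thus
$$\mathbb E_V\sum_{E_k\in I}|\psi_k(x)|^{2-s}|\psi_k(y)|^s=\int_I\mathbb E_V\Big[\rho(\sigma_x)\Big|\frac{G(y,x)}{G(x,x)}\Big|^s\Big]dE\le W^{s-1}\int_I\mathbb E_V|G(x,y)|^s\,dE .$$
Sum over $x$ and $y$. The Hölder inequalities
$$\mathrm{IPR}_k^{-1}\le\|\psi_k\|_1^2\le\sum_x|\psi_k(x)|^{2-s}\sum_y|\psi_k(y)|^s$$
complete the proof. ∎

## Supplementary Note 2: THE BAND CENTER AT LARGE DEGREE

Let $E=0$ and $W\ge K\ln K$. Put $\ell=\ln W$ and $\epsilon=K/W$, so that $\epsilon\ell\le2$ for large $K$. In this note $C$ is absolute, and $o(1)$ is uniform as $K\to\infty$. Let $P$ and $P'$ be real solutions at $W$ and $W'=(1-\delta)W$, with $0\le\delta\le1/100$. We prove
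$$\lambda(P)=(4+o(1))\,\ell/W,\qquad \lambda(P')\ge(1+\delta/2)\,\lambda(P). \tag{S2}$$
The first formula is the classical large-degree asymptotic [2,10].

With Theorem 1(c), the first formula gives $(0,K\ln K)\in\mathcal D$. It also puts every root $W\ge K\ln K$ of $K\lambda=1$ at $(4+o(1))K\ln K$. The second formula then excludes two distinct roots, as Theorem 3 requires.

**Sums of cavity variables.** Let $Z$ be a sum of at most $K$ independent variables, each with law $P$ or $P'$. Each summand has density at most $C/(W\gamma^2)$. Markov's inequality for $\sum\min(|\Gamma|,t)$ gives $\mathbb P(|Z|>t)\le C\epsilon\ln(Wt)/t$ for $t\ge1$.

If $Z=y$, some summand has modulus at least $|y|/K$. That modulus is at least $|y|/2$ unless the sum of the others exceeds $|y|/2$ in modulus. The density of $Z$ therefore satisfies
$$p_Z(y)\le\frac{C\epsilon}{y^2}\Big(1+\frac{K^2\epsilon\ln(W|y|)}{|y|}\Big)\le\frac{C\epsilon^2\ell\,W}{y^2},\qquad|y|\ge W/100 . \tag{S3}$$
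Note that $\epsilon^2\ell=o(1)$.

**Dependence on the disorder.** Let $\Delta$ be the difference of the distribution functions of $P$ and $P'$, and put $D=\sup|\Delta|$. Up to sign, $\Delta(\gamma)$ is the difference of the probabilities that $X=V-Z$ lies between $0$ and $1/\gamma$.

Replacing one summand changes the density of $X$ by at most $2D/W$. By (S3), replacing $V$ changes it by at most $C\delta/W$ on $|x|\le W/8$. This bounds $\Delta(\gamma)$ for $|\gamma|\ge8/W$. For smaller $|\gamma|$ we use $|\Delta|\le D$. Together,
$$|\Delta(\gamma)|\le C(D+\delta)\min(1,\epsilon/|\gamma|).$$

Now consider the distribution function of $X$. Replacing one summand changes it by at most the largest average of $|\Delta|$ over an interval of length $W$. Replacing $V$ changes it by at most $\delta$. So $D\le2\delta+C(D+\delta)\epsilon^2\ell$, which gives $D\le3\delta$ and
$$|\Delta(\gamma)|\le C\delta\min(1,\epsilon/|\gamma|). \tag{S4}$$

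**The kernel.** Let $f$ be the density of $U$, and put $g^\sharp(x)=g(1/x)/|x|$. Following Ref. [25], define
$$\mathcal Tg(y)=\int f(x+y)\,g^\sharp(x)\,dx,\qquad[g_1,g_2]=\int g_1^\sharp g_2 .$$
The form is symmetric. So is $\mathcal T$ with respect to it, because $[g_1,\mathcal Tg_2]=\int f\cdot(g_1^\sharp*g_2^\sharp)$. Define $\mathcal T'$ in the same way from $P'$.

Let $g_0=(1+y^2)^{-1/2}$, and let $e_\vartheta$ be the unit vector at angle $\vartheta$. Induction gives $\mathcal T^ng_0(y)=\mathbb E\|T_n(1,y)^{\mathsf T}\|^{-1}$, so
$$[g_0,\mathcal T^ng_0]=\mathbb E\int_0^\pi\|T_ne_\vartheta\|^{-1}d\vartheta .$$
The integral lies between $\pi/\|T_n\|$ and $C(1+\ln\|T_n\|)/\|T_n\|$. The $n$-th root of the expectation therefore tends to $\lambda(P)$. By positivity, the same is true with $g_*=\min(1,W/|y|)$ in place of $g_0$.

Fix $\alpha\in(0,\frac12]$. Let $\mathcal K$ be the set of functions $0\le g\le g_*$ with $g\ge1-\alpha$ on $|y|\le W/4$. For $g\in\mathcal K$ we have $g^\sharp\le\min(1/|x|,W)$, and
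$$4(1-\alpha)\ell-C\le m:=\int_{|x|\le W/16}g^\sharp\le4\ell .$$
Three bounds follow.

- Since $f\le1/W$, we have $\mathcal Tg\le(m+16)/W$ everywhere.
- By (S3), $\mathcal Tg(y)\ge(1-o(1))\,m/W$ for $|y|\le W/4$.
- For $|y|>W$, splitting the integral at $|x|=|y|/4$ and using (S3) gives $\mathcal Tg(y)\le(4+o(\ell))/|y|$.

Thus $\mathcal Tg\in\frac{m+16}W\mathcal K$, and likewise $\mathcal T'g\in\frac{m+16}{W'}\mathcal K$. Iterating, and taking $\alpha$ arbitrarily small, proves the first part of (S2).

**Monotonicity.** For $g_1,g_2\in\mathcal K$, put $a=g_1^\sharp*g_2^\sharp$ and $b(v)=\mathbb E\,a(v-Z)$. Direct integration gives
$$a(u)\le\frac{C\ln(W|u|)}{|u|}\quad(|u|\ge1),\qquad\int_{-t}^ta\le C\ln^2(Wt)\quad(t\ge1).$$
With (S3) and $\epsilon\ell\le2$, it follows that
$$b(v)\le\frac{C\ln(W|v|)}{|v|}\quad(|v|\ge W/8),\qquad\int_{-2W}^{2W}b\le C\ell^2 . \tag{S5}$$

When $Z$ has $K-1$ summands of law $P$,
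$$W[g_1,\mathcal Tg_2]=\int_{-W/2}^{W/2}b(v)\,dv\ge\ell^2 .$$
Shrinking the interval to length $W'$ changes the integral by at most $C\delta\ell$. Replacing one summand by a variable of law $P'$ changes it by at most
$$\int|\Delta(\gamma)|\,\big[b(W/2-\gamma)+b(-W/2-\gamma)\big]\,d\gamma\le C\delta\epsilon\ell^2/W ,$$
where $b$ is now formed from the other summands. The last bound follows from (S4) and (S5) on splitting at $|\gamma|=W/4$ and $|\gamma|=W$. All the replacements together contribute at most $C\delta\epsilon^2\ell^2\le C\delta$.

Hence $W'[g_1,\mathcal T'g_2]\ge(1-C\delta/\ell)\,W[g_1,\mathcal Tg_2]$. For large $K$ this gives
$$[g_1,\mathcal T'g_2]\ge(1+\delta/2)\,[g_1,\mathcal Tg_2].$$
Both operators preserve the positive multiples of $\mathcal K$. We may therefore replace the factors $\mathcal T$ in $[g_*,\mathcal T^ng_*]$ by $\mathcal T'$ one at a time. Taking $n$-th roots proves the second part of (S2). ∎
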